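\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\X}{\mathbb X}
\newcommand{\ca}{\mathcal A}
\newcommand{\ce}{\mathcal E}
\newcommand{\cf}{\mathcal F}
\newcommand{\cg}{\mathcal G}
\newcommand{\ch}{\mathcal H}
\newcommand{\cl}{\mathcal L}
\newcommand{\cm}{\mathcal M}
\newcommand{\co}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cs}{\mathcal S}
\newcommand{\cw}{\mathcal W}
\newcommand{\bd}{\mathbf d}
\newcommand{\bpi}{{\boldsymbol\pi}}
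\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Ringel-Hall algebras and Deligne's conjecture]{Ringel-Hall algebras of curves and Deligne's conjecture on counting local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective curve over $\F_q$ and $D$ a nonzero effective divisor. We define the Whittaker Ringel-Hall algebra $\ch(X,D)$ by counting extensions of vector bundles framed along $D$ against an additive character.

We prove three results. The algebra $\ch(X,D)$ is a shuffle algebra without wheel conditions, whose variables are indexed by irreducible $\ell$-adic local systems on $X\setminus D$. Its Harder-Narasimhan truncations have explicit bases. Deligne's conjecture on counting local systems holds, in every rank and genus and for tame or wild ramification, when the local monodromy is prescribed up to semisimplification: the number of irreducible local systems fixed by the $m$-th power of Frobenius has the form $\sum_i a_i\alpha_i^m$, with integers $a_i$ and Weil numbers $\alpha_i$. A special case concerns the cuspidal generators of the semi-derived Ringel-Hall algebra of a weighted projective line.
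\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Counting short exact sequences in a hereditary abelian category $\ca$ over a finite field $k=\F_q$ produces an associative algebra, the Ringel-Hall algebra of $\ca$. By the work of C.M. Ringel \cite{Ri} and J.A. Green \cite{Gr}, for the representations of a quiver it contains one half of a quantum group. T. Bridgeland \cite{Br} and M. Gorsky \cite{Go} obtained both halves from $\Z/2$-graded complexes. M. Lu and L. Peng \cite{LP} extended this construction to categories without projective objects, and identified the resulting semi-derived Ringel-Hall algebra with a Drinfeld double.

Thus every such $\ca$ has a quantum group, and one wants to know how large it is. This comes down to counting its generators, the cuspidal elements. For a quiver they are the Chevalley generators of a quantum Borcherds algebra \cite{SV}, and their number is a polynomial in $q$ \cite{BS}. For another principal example of \cite{LP}, the coherent sheaves on a weighted projective line, the quantum loop algebra of \cite{Sch} accounts only for generators of rank at most one. As M. Kapranov \cite{Kap} observed for ordinary curves, the other generators are cusp forms on $\GL_n$. By L. Lafforgue's theorem \cite{La2} they correspond to irreducible local systems with unipotent monodromy at the weighted points. Counting them is a case of the following problem.

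Let $X$ be a smooth projective geometrically connected curve over $k$, $S$ a finite set of closed points, and $U=X\setminus S$. A \emph{type} of rank $n$ is a family $\tau=(\tau_s)_{s\in S(\bar k)}$ of isomorphism classes of $n$-dimensional $\overline{\mathbb Q}_\ell$-representations, with finite image, of the inertia groups $I_s$. Let $\ce(\tau)$ be the set of isomorphism classes of irreducible local systems on $U_{\bar k}$ whose restriction to each $I_s$ has semisimplification $\tau_s$. Frobenius induces a permutation $\Fr$ of local systems and of types. If $\Fr$ fixes $\tau$, put
\[
N_m(\tau)=\big|\ce(\tau)^{\Fr^m}\big|,\qquad m\geq1.
\]
A \emph{Lefschetz function} is a finite sum $m\mapsto\sum_i a_i\alpha_i^m$, where $a_i\in\Z$ and the $\alpha_i$ are Weil $q$-numbers. P. Deligne \cite[Conjecture 2.15]{De2} conjectured that the numbers of Frobenius-fixed local systems with given ramification are of this form, as if they counted the points of a variety.

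The conjecture originates in V. Drinfeld's computation \cite{Dr} for $n=2$ and $S=\emptyset$. Deligne and Y. Flicker \cite{DF} treated principal unipotent monodromy at two or more closed points, and Flicker \cite{Fl} treated one such point in rank two. H. Yu settled the unramified case in all ranks \cite{Y1}, the tame case in rank two \cite{Y2}, and the case of generic regular semisimple tame monodromy \cite{Y3}. These proofs rest on trace formulas. To our knowledge, the general tame case and the wild case have remained open.

In this paper we prove, by means of a Ringel-Hall algebra, that $N_m(\tau)$ is a Lefschetz function for every $X$, every $S\neq\emptyset$ and every $\Fr$-fixed type $\tau$. The argument runs as follows.

Let $D$ be an effective divisor with support $S$. After some preparation in Section \ref{sec:prel}, we define in Section \ref{sec:hall} the Whittaker Ringel-Hall algebra $\ch(X,D)$. We show that it is a shuffle algebra consisting of \emph{all} symmetric Laurent polynomials in variables indexed by cusp forms (see Theorem \ref{thm:shuffle}). The functions supported on a Harder-Narasimhan truncation correspond to the polynomials whose exponents lie in an explicit polytope (see Theorem \ref{thm:basis}). This polytope depends only on the ranks of the cusp forms, and not on their ramification.

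In Section \ref{sec:hecke}, we show that the summand of $\ch(X,D)$ of type $\tau$ is cut out by an idempotent built from unramified Hecke operators, uniformly in the ground field (see Proposition \ref{prop:etau}). It follows that the dimension of its truncation is a Lefschetz function (see Theorem \ref{thm:dim}).

In Section \ref{sec:deligne}, we compare these two computations of the same dimension (see Proposition \ref{prop:count}) and obtain the conjecture by induction on the rank (see Theorem \ref{thm:main}). We also treat local systems of given total Swan conductor, and then return to weighted projective lines (see Corollaries \ref{cor:swan} and \ref{cor:wpl}).

We add a word on the scope of the result. Local monodromy is prescribed only up to semisimplification. This is the same as prescribing it exactly when each $\tau_s$ is multiplicity free. In general we do not separate the Jordan types of the unipotent part, so the formulas of \cite{DF,Fl,Y2} which do so are not contained in ours. We do not address the prediction in \cite{De2} for the value of $\sum_i a_i$. The method needs $S\neq\emptyset$; the remaining case is \cite{Y1}.

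Several ideas come from earlier work. Shuffle descriptions of Hall algebras of curves without level structure are due to \cite{Kap,KSV,NSS}; there the residual spectrum imposes wheel conditions. Ordering variables by absolute value and filtering by Newton polytopes are familiar in the theory of shuffle algebras \cite{Ne,Pa}. Our local vectors are a variant of those of Rodier \cite{Ro} and Howe, the truncation is that of \cite{La1}, and the Hecke kernels go back to Laumon \cite{Lau}.

\section{Framed bundles and Whittaker vectors}\label{sec:prel}

\subsection{Framed bundles}
Put $v=\sqrt q$, and identify $\overline{\mathbb Q}_\ell$ with $\C$. Let $g_X$ be the genus of $X$, $F$ its function field, $\A$ the ring of ad\`eles, $\co=\prod_x\co_x$, and $\varpi_x$ a uniformizer at $x$. Fix a nonzero effective divisor $D=\sum r_xx$ with support $S$, and put
\[
\kappa=2g_X-2+\deg D\geq-1,\qquad \rho_n=\kappa\, n(n-1)/2 .
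\]
Then $\rho_{n+n'}=\rho_n+\rho_{n'}+\kappa nn'$.

Let $\co_D$ be the ring of functions on $D$. Fix a nontrivial character $\psi_k$ of $k$ and a generator $\vartheta$ of $\Omega_X(D)|_D$. The character $\psi(y)=\psi_k(\Res(y\vartheta))$ of $\co_D$ is nontrivial on each ideal $\varpi_x^{r_x-1}\co_x/\varpi_x^{r_x}\co_x$.

Let $N\subset\GL_n$ be the group of \emph{lower} unitriangular matrices. We extend every additive character to $N$ by applying it to $\sum_iu_{i+1,i}$. Let $K(D)\subset J\subset\GL_n(\co)$ be the preimages of $1$ and of $N(\co_D)$. Then $\psi$ is a character of $J$. A vector on which $J$ acts through $\psi$ is called a \emph{$\psi$-vector}; we use the same term locally and for Levi subgroups.

A \emph{framed bundle} of rank $n$ is a vector bundle $E$ on $X$ with an $\co_D$-basis $\alpha=(\alpha_1,\dots,\alpha_n)$ of $E|_D$. The isomorphism classes of framed bundles form the set $\GL_n(F)\backslash\GL_n(\A)/K(D)$. Here $g$ corresponds to the bundle with completed stalks $g_x\co_x^n$, framed by the columns of $g$. We write $\deg g$ for its degree, so that $q^{\deg g}=|\det g|$.

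A free direct summand of $\co_D^n$ of rank $l$ is \emph{transversal} if it is complementary to the span of the last $n-l$ basis vectors.

\begin{lemma}\label{lem:trans}
If $W\subset\co_D^n$ is not transversal, there exists $h\in\Hom(\co_D^n/W,W)$ with $1+h\in N(\co_D)$ and $\psi(1+h)\neq1$.
\end{lemma}
\begin{proof}
The reduction of $W$ at some $x\in S$ is not transversal. Every $N$-orbit in a Grassmannian over a field contains a coordinate subspace. So we may assume that this reduction is spanned by the basis vectors indexed by a set $I\neq\{1,\dots,l\}$. Choose $i\notin I$ with $i+1\in I$. Take $h=c\,\varpi_x^{r_x-1}E_{i+1,i}$, supported at $x$, for a suitable $c\in\co_x$.
\end{proof}

We write $P=MR$ for a block upper triangular parabolic subgroup, $\delta_P$ for its modulus character, and $R^-\subset N$ for the opposite unipotent radical.

\begin{corollary}\label{cor:her}
A function on $R(\A)\backslash\GL_n(\A)$ which is a $\psi$-vector is supported on $P(\A)J$. Evaluation at $1$ identifies the $\psi$-vectors of a representation induced from $P(\A)$ with those of the inducing representation of $M(\A)$.
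\end{corollary}
\begin{proof}
Let $e$ be such a function and $\gamma\in\GL_n(\co)\setminus P(\co)J$. For some step $l$ of $P$, the summand $\gamma^{-1}\co_D^l$ is not transversal. The element $1+h$ of Lemma \ref{lem:trans} lifts to $u\in J\cap\gamma^{-1}R(\co)\gamma$. For $g\in P(\A)$ we get $e(g\gamma)=e(g\gamma u)=\psi(u)e(g\gamma)$, so $e(g\gamma)=0$. The second statement follows, since $P(\A)\cap J=(M(\A)\cap J)(R(\A)\cap K(D))$.
\end{proof}

\subsection{Local Whittaker vectors}
Let $x\in S$, $r=r_x$ and $\varpi=\varpi_x$. Extend $\psi$ from $\co_x$ to a character of $F_x$. It is trivial on $\varpi^r\co_x$ and not on $\varpi^{r-1}\co_x$.

\begin{lemma}\label{lem:local}
Let $\pi$ be an irreducible generic representation of $\GL_n(F_x)$ with conductor exponent $c$, realized in its $\psi$-Whittaker model.
\begin{itemize}
\item[(i).] A $\psi$-vector $W\in\pi$ with $W(1)=0$ is zero.
\item[(ii).] If $c\leq r$, then $\pi$ has a nonzero $\psi$-vector.
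\item[(iii).] If $\pi$ has a nonzero $\psi$-vector, then $c\leq nr$.
\end{itemize}
\end{lemma}
\begin{proof}
After conjugating by the antidiagonal permutation matrix, we may take $N$ upper triangular in this proof.

(i). We show by induction on $l\leq n-1$ that $W$ vanishes on the upper left copy of $\GL_l(F_x)$. Let $h$ lie in it, with $W(h)\neq0$. For $y\in\co_x^l$, the element $u=1+\sum_{i\leq l}y_iE_{i,l+1}$ lies in $J_x$. Hence
\[
\psi(y_l)W(h)=W(hu)=\psi((hy)_l)W(h).
\]
So the last row of $h$ is congruent to $(0,\dots,0,1)$ modulo $\varpi^r$. Then $h=u'h'\gamma$ with $u'\in N(F_x)$, $h'\in\GL_{l-1}(F_x)$ and $\gamma\equiv1\bmod\varpi^r$. This gives $W(h')\neq0$, a contradiction. Thus $W$ vanishes on the mirabolic subgroup. Restriction to that subgroup is injective on the Whittaker model \cite{BZ}, so $W=0$.

(ii). Let $W^0$ be the new vector in the Whittaker model for $y\mapsto\psi(\varpi^ry)$. It satisfies $W^0(1)\neq0$, and it is fixed by all elements of $\GL_n(\co_x)$ whose last row is congruent to $(0,\dots,0,1)$ modulo $\varpi^c$ \cite{JPSS,Ma}. Put $t=\diag(\varpi^{-r(n-1)},\dots,\varpi^{-r},1)$ and $W(g)=W^0(tgt^{-1})$. Then $W$ lies in the $\psi$-Whittaker model. It is fixed by the group $B'$ of lower triangular matrices congruent to $1$ modulo $\varpi^r$. Since $J_x=N(\co_x)B'$, the average of $W$ over $J_x$ against $\psi^{-1}$ takes the value $W^0(1)$ at $1$.

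(iii). This bound holds whenever $\pi$ has a nonzero vector fixed by the principal congruence subgroup of level $\varpi^r$ \cite{MY}.
\end{proof}

\subsection{Cusp forms}
Choose a nonzero rational differential $\omega$, and put $\psi_\A(y)=\psi_k(\Res(y\omega))$ for $y\in\A$. Choose an id\`ele $a$ such that $a\omega$ generates $\Omega_X(D)$ at every point and restricts to $\vartheta$ on $D$. Then $\deg a=\kappa$, and $\psi'(y)=\psi_\A(ay)$ restricts to $\psi$ on $\co$. Put $t_n=\diag(1,a,\dots,a^{n-1})$, so that $\deg t_n=\rho_n$. For a function $f$ on $\GL_n(F)\backslash\GL_n(\A)$ define
\[
\cw(f)=\int_{N(F)\backslash N(\A)}f(ut_n)\,\psi_\A(u)^{-1}\,du .
\]
All unipotent ad\`elic quotients are given volume one.

Consider the cuspidal automorphic representations of the groups $\GL_n(\A)$, $n\geq1$, which have a nonzero $\psi$-vector. Let $\Pi$ be a set of representatives modulo the twists by $z^{\deg}$, $z\in\C^\times$, chosen with central characters $\chi_\pi$ of finite order. For $\pi\in\Pi$, let $n_\pi$ be its rank and $e_\pi$ the order of the group $\{z\mid\pi\otimes z^{\deg}\cong\pi\}$. Then $e_\pi$ divides $n_\pi$.

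Cuspidal representations are generic and occur with multiplicity one \cite{Sha}, and nonzero spherical Whittaker functions do not vanish at $1$. So by Lemma \ref{lem:local}(i), the $\psi$-vectors of $\pi\in\Pi$ form a line, spanned by a unique $\varphi_\pi$ with $\cw(\varphi_\pi)=1$. For $\lambda\in e_\pi\Z$, let $\varphi_{\pi,\lambda}$ be the restriction of $\varphi_\pi$ to degree $\rho_{n_\pi}+\lambda$. It has finite support, because cusp forms are compactly supported modulo the center.

We use the inner product $\langle f,f'\rangle=\int f\,\overline{f'}$, where $J$ has volume one.

\begin{lemma}\label{lem:cusp}
The $\varphi_{\pi,\lambda}$ form an orthogonal basis of the space of finitely supported cuspidal $\psi$-vectors. The norm of $\varphi_{\pi,\lambda}$ does not depend on $\lambda$, and $\varphi_\pi=\sum_{\lambda\in e_\pi\Z}\varphi_{\pi,\lambda}$.
\end{lemma}
\begin{proof}
Let $n=n_\pi$. If $z^{e_\pi}=1$, then $z^{\deg}\varphi_\pi\in\pi$, and applying $\cw$ gives $z^{\deg}\varphi_\pi=z^{\rho_n}\varphi_\pi$. This proves the last assertion.

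Let $\xi$ be an id\`ele of degree one. A cuspidal $\psi$-vector supported in one degree extends to a $\xi$-invariant one, and the latter is a linear combination of twists of the $\varphi_\pi$. So the $\varphi_{\pi,\lambda}$ span.

For $\pi,\pi'$ of rank $n$, let $\beta(d)$ be the inner product of the restrictions of $\varphi_\pi$ and $\varphi_{\pi'}$ to degree $d$. Then $\beta(d+n)=\chi_\pi(\xi)\chi_{\pi'}(\xi)^{-1}\beta(d)$. For each of the $n$ solutions of $z^n\chi_\pi(\xi)=\chi_{\pi'}(\xi)$, the sum $\sum_{d\bmod n}z^d\beta(d)$ is the Petersson product of $z^{\deg}\varphi_\pi$ and $\varphi_{\pi'}$. It vanishes unless $\pi=\pi'$ and $z^{e_\pi}=1$. Hence $\beta=0$ if $\pi\neq\pi'$, and $\beta$ has period $e_\pi$ if $\pi=\pi'$.
\end{proof}

We recall the Langlands correspondence \cite[Chapter VII]{La2}; see also \cite[\S1]{DF}. To a cuspidal $\pi$ which is unramified on $U$ and has central character of finite order, it attaches an irreducible local system $\cl_\pi$ on $U$. This local system is pure of weight zero, and its Frobenius classes are the Satake parameters of $\pi$. The conductor exponent of $\pi_x$ is the Artin conductor of $\cl_\pi$ at $x$, so it lies between $\Sw_x\cl_\pi$ and $\Sw_x\cl_\pi+n_\pi$. On $U_{\bar k}$, the sheaf $\cl_\pi$ is a sum of $e_\pi$ distinct irreducible local systems, permuted cyclically by $\Fr$. This gives a bijection between the twist classes of such $\pi$ and the finite $\Fr$-orbits of irreducible local systems on $U_{\bar k}$.

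Let $L^S(T,\pi\times\pi')$ be the Rankin-Selberg Euler product over $U$, in the variable $T=q^{-s}$.

\begin{lemma}\label{lem:L}
For $\pi,\pi'\in\Pi$ we have
\[
L^S(q^{-1}y,\pi^\vee\times\pi')=\frac{P_{\pi,\pi'}(y)}{(1-y^{e_\pi})^{\delta_{\pi,\pi'}}},
\]
where $P_{\pi,\pi'}$ is a polynomial without zeros in the disc $|y|\leq1$.
\end{lemma}
\begin{proof}
Apply Grothendieck's formula to $\cl_\pi^\vee\otimes\cl_{\pi'}$ on the affine curve $U$. The group $H^0_c$ vanishes, and $H^2_c$ gives the denominator. The eigenvalues of Frobenius on $H^1_c$ have absolute value at most $q^{1/2}$ by \cite[3.3.1]{De1}.
\end{proof}

\section{Whittaker Ringel-Hall algebras}\label{sec:hall}

In this section we define the algebra $\ch(X,D)$ and determine its structure.

\subsection{The multiplication}
Let $\ch_n$ be the space of finitely supported functions on framed bundles of rank $n$ such that $f(E,\alpha u)=\psi(u)f(E,\alpha)$ for $u\in N(\co_D)$. Put $\ch_0=\C$.

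Let $E'\subset E$ be a subbundle of rank $n'$, with quotient $E''$ of rank $n''$. Assume that $E'|_D$ is transversal for the basis $\alpha$. Then there is a unique $u\in R^-(\co_D)$ such that the first $n'$ vectors of $\alpha u$ lie in $E'|_D$. They form a framing $\alpha'$ of $E'$, and the other vectors induce a framing $\alpha''$ of $E''$.

\begin{definition}
The Whittaker Ringel-Hall algebra is the space $\ch=\ch(X,D)=\bigoplus_{n\geq0}\ch_n$ with the multiplication
\[
(f'*f'')(E,\alpha)=\sum_{E'}v^{\,n''\deg E'-n'\deg E''}\,\psi(u)^{-1}f'(E',\alpha')\,f''(E'',\alpha''),
\]
where $f'\in\ch_{n'}$, $f''\in\ch_{n''}$, and $E'$ runs over the transversal subbundles of rank $n'$.
\end{definition}

The power of $v$ is Ringel's twist, up to a rescaling of the spaces $\ch_n$. In ad\`elic terms, let $f_i\in\ch_{n_i}$, and let $P$ have blocks $n_1,\dots,n_r$. For any bracketing,
\begin{equation}\label{eq:adelic}
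(f_1*\dots*f_r)(g)=\sum_{\gamma\in P(F)\backslash\GL_n(F)}e(\gamma g),
\end{equation}
where $e$ is the left $R(\A)$-invariant $\psi$-vector which restricts to $\delta_P^{1/2}f_1\otimes\dots\otimes f_r$ on $M(\A)$. So $\ch$ is associative. Unfolding \eqref{eq:adelic} gives
\begin{equation}\label{eq:adj}
\langle f_1*\dots*f_r,f\rangle=q^{(g_X-1+\deg D)\dim R}\,\big\langle f_1\otimes\dots\otimes f_r,\ \delta_P^{-1/2}f_P\big\rangle_M ,
\end{equation}
where $f_P$ is the constant term of $f$ along $P$.

\subsection{Truncation and generators}
Let $p$ be a real function on $\{0,\dots,n\}$ with $p(0)=0$, $p(n)=d\in\Z$ and
\begin{equation}\label{eq:concave}
2p(l)-p(l-1)-p(l+1)>\max(\kappa,0)\qquad(0<l<n).
\end{equation}
A bundle of rank $n$ and degree $d$ is \emph{$p$-bounded} if each subbundle of rank $l$ has degree at most $p(l)$. There are only finitely many such bundles. The degree $d$ part of $\ch_n$ is the orthogonal sum of the spaces $\ch^{\leq p}$ and $\ch^{>p}$ of functions supported on the $p$-bounded bundles and on the other bundles.

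\begin{lemma}\label{lem:trunc}
The space $\ch^{>p}$ is spanned by the products $f'*f''$ of rank $n$ and degree $d$, where $f'$ is homogeneous of rank $l$ and degree greater than $p(l)$, with $0<l<n$.
\end{lemma}
\begin{proof}
These products clearly lie in $\ch^{>p}$. Conversely, let $0\neq f\in\ch^{>p}$ be supported on the $N(\co_D)$-orbit of $(E,\alpha)$. Let $p_E$ be the Harder-Narasimhan polygon of $E$, and choose $l$ maximizing $p_E(l)-p(l)$. This maximum is positive, and $p_E$ satisfies \eqref{eq:concave} at $l$. Hence the Harder-Narasimhan filtration has a member $E'$ of rank $l$, with $\deg E'>p(l)$ and $\mu_{\min}(E')-\mu_{\max}(E'')>\kappa$. By Serre duality $\Ext^1(E'',E'(-D))=0$. So $E\cong E'\oplus E''$, and every map $E''|_D\to E'|_D$ lifts to a map $E''\to E'$.

If $E'$ were not transversal, a lift of the element $1+h$ of Lemma \ref{lem:trans} would be an automorphism of $E$ forcing $f=0$. So $E'$ is transversal. After moving $\alpha$ in its orbit and adjusting the splitting, we have $(E,\alpha)\cong(E',\alpha')\oplus(E'',\alpha'')$. Automorphisms of the summands extend to $E$. Therefore the orbits of $(E',\alpha')$ and $(E'',\alpha'')$ support nonzero $\psi$-vectors $f'$ and $f''$. The product $f'*f''$ is supported on the orbit of $(E,\alpha)$. It is nonzero there, because $E'$ is the only subbundle of $E$ with its rank and degree. So $f$ is a multiple of $f'*f''$.
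\end{proof}

For $\bpi=(\pi_1,\dots,\pi_r)\in\Pi^r$ we write $n_i=n_{\pi_i}$ and $e_i=e_{\pi_i}$. For $\lambda\in\prod_ie_i\Z$, put
\[
\theta_{\bpi,\lambda}=\varphi_{\pi_1,\lambda_1}*\dots*\varphi_{\pi_r,\lambda_r}.
\]

\begin{proposition}\label{prop:gen}
The elements $\theta_{\bpi,\lambda}$ span $\ch$.
\end{proposition}
\begin{proof}
Fix a rank and a degree. The span of the products of elements of smaller rank contains $\ch^{>p}$, and $\ch^{\leq p}$ is finite-dimensional. So this span has an orthogonal complement. By \eqref{eq:adj} and Corollary \ref{cor:her}, the complement consists of cusp forms. Now use Lemma \ref{lem:cusp} and induction on the rank.
\end{proof}

\subsection{Eisenstein series}
By \eqref{eq:adelic}, the series
\[
\Eis_\bpi(z)=\sum_\lambda\theta_{\bpi,\lambda}\,z_1^{\lambda_1}\cdots z_r^{\lambda_r}
\]
is the Eisenstein series of a $\psi$-vector $e_{\bpi,z}$ in the representation induced from $\bigotimes_i\pi_i\otimes z_i^{\deg}$. We use the following facts from \cite[II.1.5, II.1.7, IV.1]{MW}. The series converges for $|z_1|\gg\dots\gg|z_r|$ and is rational in $z$. It is unchanged when $e_{\bpi,z}$ is replaced by its image under a standard intertwining operator $M(w,z)$. Its constant term along an associate parabolic subgroup is the sum of the corresponding vectors $M(w,z)e_{\bpi,z}$. Its other constant terms are orthogonal to cusp forms.

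\begin{lemma}\label{lem:whit}
There is a constant $C>0$, depending only on the multiset $\{n_1,\dots,n_r\}$, such that
\[
\cw(\Eis_\bpi(z))=C\prod_{i<j}\frac{\chi_{\pi_j}(a)^{n_i}\,z_j^{\kappa n_in_j}}{L^S(q^{-1}z_j/z_i,\ \pi_i\times\pi_j^\vee)} .
\]
\end{lemma}
\begin{proof}
We follow the Langlands-Shahidi computation \cite[\S7.1]{Sh}. Put $t=t_n$ and $N_M=N\cap M$, and let
\[
e^\natural(g)=\int_{N_M(F)\backslash N_M(\A)}e_{\bpi,z}(ug)\,\psi_\A(u)^{-1}du .
\]
Only the open double coset $P(F)N(F)$ contributes to $\cw(\Eis_\bpi(z))$. After the substitution $u\mapsto tut^{-1}$, we obtain
\[
\cw(\Eis_\bpi(z))=\delta_P(t)^{-1}\int_{R^-(\A)}e^\natural(tu)\,\psi'(u)^{-1}du .
\]
The integrand is a product of local functions. At $x\in S$ it is supported on $R^-(F_x)\cap P(F_x)J_x=R^-(\co_x)$, where it is constant. At $x\notin S$, the Casselman-Shalika formula \cite{CS} shows that the local integral is the value at $1$, times the volume of $R^-(\co_x)$, divided by the Euler factors at $x$ of the displayed $L$-functions.

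The $j$-th block of $t$ is $a^{n_1+\dots+n_{j-1}}t_{n_j}$, and $\cw(\varphi_{\pi_j})=1$. Hence
\[
e^\natural(t)=\delta_P(t)^{1/2}\prod_{i<j}\chi_{\pi_j}(a)^{n_i}z_j^{\kappa n_in_j}.
\]
So the formula holds with $C=\delta_P(t)^{-1/2}\operatorname{vol}R^-(\co)$. Finally, $\delta_P(t)=\delta_B(t_n)/\prod_i\delta_B(t_{n_i})$, where $B$ denotes the Borel subgroups. This does not depend on the order of the blocks.
\end{proof}

Let $e^*_{\bpi,z}$ and $\Eis^*_\bpi(z)$ be the quotients of $e_{\bpi,z}$ and $\Eis_\bpi(z)$ by $\cw(\Eis_\bpi(z))$. By Corollary \ref{cor:her}, the $\psi$-vectors of each induced representation form a line. So $M(w,z)e^*_{\bpi,z}$ is a multiple of $e^*_{w\bpi,wz}$. Applying $\cw$ to the functional equation, we find
\begin{equation}\label{eq:fe}
M(w,z)e^*_{\bpi,z}=e^*_{w\bpi,wz},\qquad \Eis^*_\bpi(z)=\Eis^*_{w\bpi}(wz).
\end{equation}

\subsection{An isomorphism with a shuffle algebra}
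For $\pi,\pi'\in\Pi$ of ranks $n,n'$, put
\[
\zeta_{\pi,\pi'}(z,z')=\chi_{\pi'}(a)^{n}\,z'^{\,-\kappa nn'}\,L^S(q^{-1}z'/z,\ \pi^\vee\times\pi').
\]
It is a rational function of $z^{e_\pi}$ and $z'^{\,e_{\pi'}}$. Since the $\pi_i$ are unitary, Lemma \ref{lem:whit} reads
\begin{equation}\label{eq:conj}
\overline{\cw(\Eis_\bpi(\bar z))}=C\prod_{i<j}\zeta_{\pi_i,\pi_j}(z_i,z_j)^{-1}.
\end{equation}

For a finitely supported function $\bd:\Pi\to\mathbb N$, take variables $z_{\pi,i}$ with $1\leq i\leq\bd(\pi)$. Put
\[
A_\bd=\C[z_{\pi,i}^{\pm e_\pi}],\qquad \mathfrak S_\bd=\prod_\pi\mathfrak S_{\bd(\pi)},\qquad \cs_\bd=A_\bd^{\mathfrak S_\bd}.
\]
The \emph{shuffle algebra} is $\cs=\bigoplus_\bd\cs_\bd$. The product of $Q\in\cs_\bd$ and $Q'\in\cs_{\bd'}$ is
\[
\sum Q(z)\,Q'(z')\prod\zeta_{\pi,\pi'}(z_{\pi,i},z'_{\pi',j}),
\]
summed over all ways of dividing the variables of $\bd+\bd'$ into sets $z$ and $z'$ of sizes $\bd$ and $\bd'$. The simple poles allowed by Lemma \ref{lem:L} cancel in this sum. We are ready for the structure theorem.

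\begin{theorem}\label{thm:shuffle}
There is an isomorphism of algebras $\Theta:\ch(X,D)\to\cs$ with $\Theta(\varphi_{\pi,\lambda})=z_{\pi,1}^\lambda$. It sends the part of rank $n$ and degree $\rho_n+d$ to homogeneous Laurent polynomials of degree $d$.
\end{theorem}
\begin{proof}
An ordering of the variables of $\bd$ determines a sequence $\bpi$ and a tuple $z$. By \eqref{eq:fe}, the series $\Eis^*_\bd(z):=\Eis^*_\bpi(z)$ does not depend on the ordering.

We compute $\langle\theta_{\bpi',\lambda},\Eis^*_\bd(\bar z)\rangle$ from \eqref{eq:adj}, the formula for the constant term, \eqref{eq:fe}, \eqref{eq:conj} and Lemma \ref{lem:cusp}. It vanishes unless $\bpi'$ is the sequence of an ordering of $\bd$. In that case it equals
\[
c_\bd\sum z_1^{\lambda_1}\cdots z_r^{\lambda_r}\prod_{i<j}\zeta_{\pi'_i,\pi'_j}(z_i,z_j),
\]
where the sum is over the orderings with sequence $\bpi'$, and $c_\bd>0$ depends only on $\bd$. This sum is the shuffle product of the monomials $z_{\pi'_i,1}^{\lambda_i}$. Define
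\[
\Theta(f)_\bd=c_\bd^{-1}\langle f,\Eis^*_\bd(\bar z)\rangle .
\]
By Proposition \ref{prop:gen}, $\Theta$ takes values in $\cs$ and is an algebra homomorphism. The claim on degrees holds for the $\theta_{\bpi,\lambda}$, by the formula for $\rho_{n+n'}$.

By \eqref{eq:conj}, for every ordering of $\bd$ we have
\begin{equation}\label{eq:coef}
\sum_\lambda\langle f,\theta_{\bpi,\lambda}\rangle z^\lambda=C\,c_\bd\,\Theta(f)_\bd(z)\prod_{i<j}\zeta_{\pi_i,\pi_j}(z_i,z_j)^{-1},
\end{equation}
where the right side is expanded in the variables $z_j/z_i$ with $i<j$. So if $\Theta(f)=0$, then $f$ is orthogonal to all $\theta_{\bpi,\lambda}$, and hence $f=0$.

It remains to prove surjectivity. Let $\Delta=\prod_\pi\prod_{i<j}(z_{\pi,i}^{e_\pi}-z_{\pi,j}^{e_\pi})$. For each ordering $\sigma$ of the variables, Lemma \ref{lem:L} gives
\[
\prod_{i<j}\zeta_{\pi_i,\pi_j}(z_i,z_j)=Q_\sigma/\Delta,
\]
where $Q_\sigma\in A_\bd$ is a unit times $\prod_{i<j}P_{\pi_i,\pi_j}(z_j/z_i)$. The image of $\Theta$ contains $\sum_{w\in\mathfrak S_\bd}w(hQ_\sigma/\Delta)$ for all $h\in A_\bd$.

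At any point of the torus, we can choose $\sigma$ so that $|z_1|\geq\dots\geq|z_r|$. Then $Q_\sigma$ does not vanish there, by Lemma \ref{lem:L}. So the $Q_\sigma$ generate the unit ideal of $A_\bd$. Hence the image contains $\sum_ww(h/\Delta)$ for all $h\in A_\bd$. Taking $h=Q\Delta$ with $Q\in\cs_\bd$ finishes the proof.
\end{proof}

\subsection{A basis of the truncation}
From now on we put $b=\kappa+1\geq0$ and, for a given rank $n$,
\[
p(l)=\rho_l+b\,l(n-l).
\]
This function satisfies \eqref{eq:concave}, and $p(n)=\rho_n$. Consider a finite family of objects with ranks $n_i$ adding up to $n$, labelled by integers $\lambda_i$. Write $n_I=\sum_{i\in I}n_i$. We call the family \emph{admissible} if
\begin{equation}\label{eq:adm}
\sum_i\lambda_i=0,\qquad \sum_{i\in I}\lambda_i\leq b\,n_I(n-n_I)\quad\text{for every subset }I.
\end{equation}

\begin{theorem}\label{thm:basis}
The space $\Theta(\ch^{\leq p})$ has a basis consisting of the symmetrized monomials $\prod_iz_i^{\lambda_i}$, indexed by the admissible multisets $\{(\pi_i,\lambda_i)\}$ with $\pi_i\in\Pi$ and $\lambda_i\in e_{\pi_i}\Z$.
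\end{theorem}
\begin{proof}
Let $f\in\ch_n$ have degree $\rho_n$, so that $\Theta(f)$ has degree zero. By Lemma \ref{lem:trunc} and Proposition \ref{prop:gen}, $f$ lies in $\ch^{\leq p}$ if and only if $\langle f,\theta_{\bpi,\lambda}\rangle=0$ whenever, for some $0<s<r$,
\[
\sum_{i\leq s}(\rho_{n_i}+\lambda_i)>p(l),\qquad\text{where } l=n_1+\dots+n_s .
\]
Equivalently, for all $\bpi$ and $s$, every term of the series \eqref{eq:coef} has total degree at most
\[
b\,l(n-l)+\kappa\sum_{i<j\leq s}n_in_j
\]
in $z_1,\dots,z_s$.

The product $\prod_{i<j}\zeta_{\pi_i,\pi_j}^{-1}$ equals $\prod_{i<j}z_j^{\kappa n_in_j}$ times a power series in the $z_{i+1}/z_i$ with nonzero constant term. Each $z_{i+1}/z_i$ has degree $0$ or $-1$ in $z_1,\dots,z_s$, and we are working in an integral domain. So the highest degree of \eqref{eq:coef} in $z_1,\dots,z_s$ is that of $\Theta(f)_\bd$, plus $\kappa\sum_{i<j\leq s}n_in_j$.

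Every subset of the variables is an initial segment of some ordering. Thus $f\in\ch^{\leq p}$ if and only if every monomial of $\Theta(f)$ satisfies \eqref{eq:adm}. The result follows from Theorem \ref{thm:shuffle}.
\end{proof}

\section{Hecke operators and local monodromy}\label{sec:hecke}

We now fix $X$, $D$ and $n$, and vary the ground field. For $m\geq1$, we apply Section \ref{sec:hall} to the base change of $(X,D,\vartheta)$ to $k_m=\F_{q^m}$, with the character $\psi_k\circ\Tr_{k_m/k}$. We indicate this by a superscript $(m)$. The numbers $\kappa$ and $b$ and the function $p$ do not change.

We identify $\ch_n^{(m)}$ with the sum of the spaces $\cs_\bd^{(m)}$ such that $\sum_\pi\bd(\pi)n_\pi=n$. Let $\cl_\bd$ be the local system $\bigoplus_\pi\cl_\pi^{\oplus\bd(\pi)}$ on $U_{\bar k}$. The \emph{type of $\bd$} is the family of semisimplifications of its local monodromies. It is a type, by Grothendieck's monodromy theorem. Let $\ch^{(m)}_\tau$ be the sum of the $\cs_\bd^{(m)}$ of type $\tau$.

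\subsection{Hecke operators attached to a sheaf}
Let $V$ be the standard representation of $\GL_n$, its dual, or their tensor product. Let $\cg$ be a local system with finite monodromy on a nonempty open subset $U'\subset U$ defined over $k$. By the Satake isomorphism there are unramified Hecke operators $T_j^{(m)}=T_j^{(m)}(V,\cg)$, $j\geq0$, such that $\sum_jT_j^{(m)}t^j$ acts on a representation with Satake parameters $A_y$ by
\[
\prod_{y\in|U'_{k_m}|}\det\big(1-t^{\deg y}\,V(A_y)\otimes(\Frob_y|\cg)\big)^{-1}.
\]

We need the following standard consequence of the geometric Satake equivalence; see \cite{MV}, \cite[Th\'eor\`eme 1.17]{VL}, and \cite{Lau} for the standard representation.

\smallskip\noindent
(G) \emph{There is a self-correspondence of the stack of framed bundles over $k$, whose projections are representable and of finite type, and a mixed complex on it whose trace function over $k_m$ is the kernel of $T_j^{(m)}$ for every $m$.}
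\smallskip

The correspondence is a bounded part of the Hecke stack over $\Sym^jU'$. To get the complex, one tensors the Satake sheaf of $V^{\boxtimes j}$ over $(U')^j$ with $\cg^{\boxtimes j}$, pushes forward, and takes $\mathfrak S_j$-invariants, with a suitable shift and Tate twist.

The Eisenstein series are Hecke eigenfunctions, and for $|z_i|=1$ they are induced from unitary representations. So the definition of $\Theta$ shows that $\sum_jT_j^{(m)}t^j$ acts on $\cs_\bd^{(m)}$ as multiplication by the $L$-function
\begin{equation}\label{eq:eigen}
L(U'_{k_m},\,V(\cl_{\bd,z})\otimes\cg,\,t).
\end{equation}
Here $\cl_{\bd,z}$ is the direct sum of the Weil sheaves obtained from the $\cl_\pi$ by multiplying Frobenius by the $z_{\pi,i}$. Its restriction to $U_{\bar k}$ is $\cl_\bd$.

For a local system $\cf$ on $U'_{\bar k}$ with quasi-unipotent local monodromy, let $\cf_s^u$ be the largest subspace on which $I_s$ acts unipotently. Put
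\[
j(\cf)=\dim H^1_c(U'_{\bar k},\cf),\qquad h(\cf)=\sum_{s\in(X\setminus U')(\bar k)}\dim\cf_s^u .
\]

\begin{lemma}\label{lem:det}
Let $\cf$ be a lisse Weil sheaf on $U'_{k_m}$ with $H^0(U'_{\bar k},\cf)=0=H^2_c(U'_{\bar k},\cf)$. Then $j(\cf^\vee)=j(\cf)$, and
\[
\det(\Frob|H^1_c(\cf))\,\det(\Frob|H^1_c(\cf^\vee))=q^{m(j(\cf)-h(\cf))}.
\]
\end{lemma}
\begin{proof}
There is an exact sequence
\[
0\to\bigoplus_sH^0(I_s,\cf)\to H^1_c(\cf)\to H^1(\cf)\to\bigoplus_sH^1(I_s,\cf)\to0 .
\]
The outer terms are the kernel and the cokernel of the monodromy operator $\bigoplus_s\cf_s^u\to\bigoplus_s\cf_s^u(-1)$. So $\dim H^1(\cf)=j(\cf)$, and
\[
\det(\Frob|H^1_c(\cf))=q^{-mh(\cf)}\det(\Frob|H^1(\cf)).
\]
By Poincar\'e duality, $H^1_c(\cf^\vee)\cong H^1(\cf)^\vee(-1)$. The lemma follows.
\end{proof}

\subsection{Idempotents}
Let $\cR$ be the commutative ring of sequences $(A^{(m)})_{m\geq1}$ of operators on the spaces $\ch_n^{(m)}$ generated by all sequences $T_j(V,\cg)$, together with the scalar sequences $q^{\pm m}$ and $(q^{cm}-1)^{-1}$ for $c\geq1$.

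We say that $\cg$ is \emph{good} if $\cg=\cg'\otimes\ca$, where $\ca$ has rank one and is ramified at a point $y_0\in U$ at which $\cg'$ is unramified. In this case $V(\cl_\bd)\otimes\cg$ has neither invariants nor coinvariants under inertia at $y_0$. So Lemma \ref{lem:det} applies, and \eqref{eq:eigen} equals $\det(1-t\Frob|H^1_c)$. Write $j(\bd)$ and $h(\bd)$ for the invariants $j$ and $h$ of $V(\cl_\bd)\otimes\cg$.

\begin{lemma}\label{lem:idem}
Let $\cg$ be good. The numbers $j(\bd)$ and $h(\bd)$ are bounded independently of $\bd$ and $m$. For all integers $j,h$, the sequence $\varepsilon_{j,h}$ of projections onto the sum of the $\cs_\bd^{(m)}$ with $j(\bd)=j$ and $h(\bd)=h$ belongs to $\cR$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:local}(iii), the Swan conductors of $\cl_\bd$ are bounded independently of $\bd$ and $m$. So the same holds for $V(\cl_\bd)\otimes\cg$. The Grothendieck-Ogg-Shafarevich formula now bounds $j(\bd)$, and $h(\bd)$ is clearly bounded. Let $\Lambda$ be a finite set of integers containing all values of $j(\bd)-h(\bd)$.

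We use descending induction on $j$. By the induction hypothesis, the projection $\varepsilon_{\leq j}=1-\sum_{j'>j,\,h'}\varepsilon_{j',h'}$ lies in $\cR$. Put
\[
Y=\varepsilon_{\leq j}\,T_j(V,\cg)\,T_j(V^\vee,\cg^\vee)\in\cR .
\]
By Lemma \ref{lem:det}, $Y^{(m)}$ acts on $\cs^{(m)}_\bd$ by the scalar $q^{m(j-h(\bd))}$ if $j(\bd)=j$, and by zero otherwise. If $w=j-h$ is not in $\Lambda$, then $\varepsilon_{j,h}=0$. Otherwise
\[
\varepsilon_{j,h}=q^{-mw}\,Y\prod_{w'\in\Lambda\setminus\{w\}}\frac{Y-q^{mw'}}{q^{mw}-q^{mw'}}\in\cR .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:etau}
Let $\tau$ be a type of rank $n$ fixed by $\Fr$. The sequence $\varepsilon_\tau$ of projections of $\ch_n^{(m)}$ onto $\ch_\tau^{(m)}$ belongs to $\cR$.
\end{proposition}
\begin{proof}
We first globalize $\tau$. Let $x\in S$ have residue field $k(x)$, and let $s$ be a $k(x)$-point above it. Since $\tau$ is fixed by $\Fr$, the representation $\tau_s^\vee$ extends to a representation of the Galois group of $F_x$ with finite image. By the Katz-Gabber theorem \cite{Ka}, this is the local representation at $0$ of a local system with finite monodromy on $\mathbb G_m$ over $k(x)$. Pull it back along a rational function on $X_{k(x)}$ which is a uniformizer at $s$ and a unit at the other points above $S$. Then push it forward to $X$, and take the sum over $x\in S$. We obtain a local system $\cg_\tau$ with finite monodromy on an open subset $U''\subset U$, such that
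\[
\cg_\tau|_{I_s}\cong\tau_s^\vee\oplus\mathbf 1^{\oplus c}\quad\text{for all } s\in S(\bar k),\qquad c=n(|S(\bar k)|-1).
\]
Choose $y_0\in U''$, and an Artin-Schreier sheaf $\ca$ which is ramified at $y_0$ and nowhere else.

Let $\sigma$ be the type of $\bd$, and write $(\sigma,\sigma')=\sum_s\dim\Hom_{I_s}(\sigma_s,\sigma'_s)$. Let $V_0$ be the standard representation. Apply Lemma \ref{lem:idem} to the pairs $(V_0,\ca)$, $(V_0\otimes V_0^\vee,\ca)$ and $(V_0,\cg_\tau\otimes\ca)$. The three values of $h(\bd)$ are
\[
(\sigma,\mathbf 1),\qquad(\sigma,\sigma),\qquad(\sigma,\tau)+c\,(\sigma,\mathbf 1)+c',
\]
where $c'$ comes from the points of $U\setminus U''$ and does not depend on $\bd$ or $m$. They determine the number $(\sigma,\sigma)-2(\sigma,\tau)+(\tau,\tau)$, which vanishes exactly when $\sigma=\tau$. So $\varepsilon_\tau$ is a finite sum of products of the idempotents of Lemma \ref{lem:idem}.
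\end{proof}

\subsection{Traces}
Call a polynomial a \emph{denominator} if it is a product of a power of the variable $y$ and of factors $y^c-1$. The next lemma uses a classical argument of Pisot.

\begin{lemma}\label{lem:pisot}
Let $L$ be a Lefschetz function and $Q$ a denominator. If $G(m)=L(m)/Q(q^m)$ is an integer for all $m\geq1$, then $G$ is a Lefschetz function.
\end{lemma}
\begin{proof}
Expand $1/Q$ in powers of $q^{-m}$. This gives an absolutely convergent sum $G(m)=\sum_\alpha a_\alpha\alpha^m$ over distinct Weil numbers, with $a_\alpha\in\Z$. For each $\epsilon>0$, only finitely many of these numbers satisfy $|\alpha|\geq\epsilon$. Choose a nonzero polynomial $H=\sum_iH_iy^i\in\Z[y]$ which vanishes at all those with $|\alpha|\geq1$. Then
\[
\sum_iH_iG(m+i)=\sum_\alpha a_\alpha H(\alpha)\alpha^m
\]
is an integer which tends to zero. So it vanishes for large $m$. A nontrivial finite sum $\sum c_\alpha\alpha^m$ in which all $\alpha$ have absolute value $\varrho$ is not $o(\varrho^m)$. Applying this to the nonzero terms of largest absolute value, we see that $a_\alpha H(\alpha)=0$ for all $\alpha$. Hence only finitely many $a_\alpha$ are nonzero.
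\end{proof}

\begin{theorem}\label{thm:dim}
Let $\tau$ be a type of rank $n$ fixed by $\Fr$. Then
\[
G_m(\tau)=\dim\big(\ch^{(m)}_\tau\cap\ch^{(m),\leq p}\big)
\]
is a Lefschetz function of $m$.
\end{theorem}
\begin{proof}
Let $1_p$ be multiplication by the characteristic function of the $p$-bounded bundles of degree $\rho_n$. By Theorem \ref{thm:basis}, $\varepsilon_\tau^{(m)}$ preserves $\ch^{(m),\leq p}$. So $G_m(\tau)=\Tr(1_p\,\varepsilon_\tau^{(m)})$. By Proposition \ref{prop:etau} and Lemma \ref{lem:pisot}, it suffices to prove the following: if $T$ is a product of sequences $T_j(V,\cg)$, then $\Tr(1_pT^{(m)}|\ch_n^{(m)})$ is a Lefschetz function divided by the value of a denominator at $q^m$.

Property (G) is preserved by composition, so it holds for $T$, with some complex $\mathcal K$. Let $\mathfrak Z$ be the stack classifying the following data: a $p$-bounded framed bundle $(E,\alpha)$ of degree $\rho_n$, an element $u$ of the Weil restriction of $N$ from $\co_D$ to $k$, and a point of the correspondence joining $(E,\alpha)$ to $(E,\alpha u)$. Averaging over $N(\co_D\otimes k_m)$ against $\psi^{-1}$ is the projection onto $\ch_n^{(m)}$. Therefore
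\[
\Tr(1_pT^{(m)}|\ch_n^{(m)})=\frac1{|N(\co_D\otimes k_m)|}\sum_{x\in\mathfrak Z(k_m)/\cong}\frac{\Tr(\Frob_x|\mathcal K\otimes\ca_\psi)}{|\Aut x|},
\]
where $\ca_\psi$ is the Artin-Schreier sheaf with trace function $\psi(u)^{-1}$.

The $p$-bounded framed bundles form a quotient of a scheme of finite type by some $\GL_\nu$. The stack $\mathfrak Z$ is representable and of finite type over this quotient. So $\mathfrak Z=[Z/\GL_\nu]$ for an algebraic space $Z$ of finite type over $k$. By Lang's theorem, the last sum is the sum of the traces over $Z(k_m)$, divided by $|\GL_\nu(k_m)|$. The sum over $Z(k_m)$ is a Lefschetz function, by Grothendieck's trace formula and \cite[3.3.1]{De1}. Finally, $|N(\co_D\otimes k_m)|\,|\GL_\nu(k_m)|$ is the value of a denominator at $q^m$.
\end{proof}

\section{Deligne's conjecture}\label{sec:deligne}

\subsection{A counting formula}
Let $S\neq\emptyset$, and let $\tau$ be a type of rank $n$ fixed by $\Fr$. Choose $D$ with support $S$ such that
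\begin{equation}\label{eq:D}
r_x\geq n+\Sw(\tau_s)\quad\text{for all $x\in S$ and all $s$ above $x$.}
\end{equation}
Let $\cm(\tau)$ be the set of admissible multisets $\{(\cl_i,\lambda_i)\}$, where the $\cl_i$ are isomorphism classes of irreducible local systems on $U_{\bar k}$, the $\lambda_i$ are integers, and $\bigoplus_i\cl_i$ has semisimplified local monodromy $\tau$. The permutation $\Fr$ acts on $\cm(\tau)$ through the $\cl_i$.

\begin{proposition}\label{prop:count}
For all $m\geq1$ we have $G_m(\tau)=|\cm(\tau)^{\Fr^m}|$.
\end{proposition}
\begin{proof}
By Theorem \ref{thm:basis}, $G_m(\tau)$ is the number of admissible multisets $\{(\pi_i,\lambda_i)\}$ of type $\tau$, with $\pi_i\in\Pi^{(m)}$ and $\lambda_i\in e_i\Z$. Replace each pair $(\pi_i,\lambda_i)$ by the $e_i$ pairs $(\cl,\lambda_i/e_i)$, where $\cl$ runs over the $\Fr^m$-orbit attached to $\pi_i$.

If we ignore admissibility, this is a bijection onto the $\Fr^m$-fixed multisets of type $\tau$. Indeed, such a multiset is a union of finite orbits, and each orbit comes from a cuspidal representation. Its conductor exponents are at most $r_x$ by \eqref{eq:D}. So it has a nonzero $\psi$-vector by Lemma \ref{lem:local}(ii).

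It remains to show that \eqref{eq:adm} holds for all subsets of the new multiset as soon as it holds for unions of the orbits. Consider
\[
\Phi(I)=\sum_{i\in I}\lambda_i-b\,n_I(n-n_I).
\]
Since $b\geq0$, we have $\Phi(I\cup I')+\Phi(I\cap I')\geq\Phi(I)+\Phi(I')$. So there is a unique largest subset on which $\Phi$ attains its maximum. This subset is stable under every permutation which preserves ranks and labels. In particular it is a union of the orbits, and so the maximum of $\Phi$ is at most zero.
\end{proof}

\subsection{The main theorem}
Let $Z$ be a set with a permutation $\Fr$. We say that $Z$ is \emph{$q$-Lefschetz} if $m\mapsto|Z^{\Fr^m}|$ is finite and is a Lefschetz function. Equivalently, these numbers are the supertraces of the powers of an automorphism of a finite-dimensional $\Z/2$-graded vector space, whose eigenvalues are Weil $q$-numbers.

\begin{lemma}\label{lem:sets}
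Finite disjoint unions, finite products and symmetric powers of $q$-Lefschetz sets are $q$-Lefschetz. If $\Fr$ permutes sets $Z_1,\dots,Z_d$ cyclically and $(Z_1,\Fr^d)$ is $q^d$-Lefschetz, then $\bigsqcup_iZ_i$ and $\prod_iZ_i$ are $q$-Lefschetz.
\end{lemma}
\begin{proof}
Apply to the graded vector spaces, respectively, direct sum, tensor product, symmetric power, induction and tensor induction, with the Koszul sign rule. For symmetric powers, the fixed points of $\Fr^m$ and its supertraces both have the generating series $\exp(\sum_j|Z^{\Fr^{mj}}|t^j/j)$. For tensor induction, both equal $|Z_1^{\Fr^{\operatorname{lcm}(m,d)}}|^{\gcd(m,d)}$. The other cases are clear.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective geometrically connected curve over $\F_q$, let $S$ be a nonempty finite set of closed points, and let $\tau$ be any type fixed by $\Fr$. There exist finitely many integers $a_i$ and Weil $q$-numbers $\alpha_i$ such that
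\[
N_m(\tau)=\sum_ia_i\alpha_i^m\qquad\text{for all }m\geq1.
\]
\end{theorem}
\begin{proof}
We use induction on the rank $n$ of $\tau$, for all finite ground fields at once. By Theorem \ref{thm:dim} and Proposition \ref{prop:count}, the set $\cm(\tau)$ is $q$-Lefschetz.

For a multiset in $\cm(\tau)$, let $\mu(\tau',\lambda)$ be the number of its members $(\cl,\lambda)$ with $\cl\in\ce(\tau')$. Only finitely many types $\tau'$ occur, since each $\tau'_s$ is a summand of $\tau_s$. The labels $\lambda$ are bounded by \eqref{eq:adm}, and admissibility depends only on $\mu$. So we have a finite decomposition
\[
\cm(\tau)=\bigsqcup_\mu\cm_\mu,\qquad\cm_\mu=\prod_{\tau',\lambda}\Sym^{\mu(\tau',\lambda)}\ce(\tau'),
\]
whose pieces are permuted by $\Fr$. The multisets with one element form a single piece, equal to $\ce(\tau)$. Every other piece involves only types of rank less than $n$.

Consider one of these other pieces, and let $d$ be the length of its $\Fr$-orbit. Then $\Fr^d$ permutes the factors of $\cm_\mu$. A factor in a cycle of length $d'$ is a symmetric power of some $\ce(\tau')$ with $\tau'$ fixed by $\Fr^{dd'}$. This set is $q^{dd'}$-Lefschetz, by the induction hypothesis over $k_{dd'}$. By Lemma \ref{lem:sets}, $\cm_\mu$ is $q^d$-Lefschetz, and the union of its $\Fr$-orbit is $q$-Lefschetz. Thus $N_m(\tau)$ is a difference of two Lefschetz functions.
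\end{proof}

The same argument applies when only the amount of wild ramification is prescribed.

\begin{corollary}\label{cor:swan}
Let $S\neq\emptyset$, $n\geq1$ and $w\geq0$. The number of $\Fr^m$-fixed irreducible local systems of rank $n$ on $U_{\bar k}$ with $\sum_s\Sw_s=w$ is a Lefschetz function of $m$.
\end{corollary}
\begin{proof}
Take $r_x=n+w$. For the pair $(V_0,\ca)$ in the proof of Proposition \ref{prop:etau}, the Grothendieck-Ogg-Shafarevich formula shows that $j(\bd)-\sum_s\Sw_s\cl_\bd$ is independent of $\bd$ and $m$. By Lemma \ref{lem:idem}, the projection onto total Swan conductor $w$ therefore belongs to $\cR$. Rank and total Swan conductor are additive and $\Fr$-invariant. So the proofs of Theorem \ref{thm:dim}, Proposition \ref{prop:count} and Theorem \ref{thm:main} apply with these two invariants in place of the type.
\end{proof}

\subsection{Weighted projective lines}
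Let $\X$ be a weighted projective line, or more generally a weighted curve, with underlying curve $X$ and a nonempty set $S$ of weighted points. The Ringel-Hall algebra of $\operatorname{coh}(\X)$ embeds in the semi-derived Ringel-Hall algebra \cite{LP}. Vector bundles on $\X$ are vector bundles on $X$ with flags at $S$, so functions on them are automorphic functions of parahoric level. We say that a cuspidal representation $\pi$ \emph{occurs} in the algebra if it contains such a function which is nonzero. We call $\pi$ \emph{absolutely cuspidal} if $e_\pi=1$. The following is an analogue of the polynomiality theorem for quivers \cite{BS}.

\begin{corollary}\label{cor:wpl}
Assume that all weights of $\X$ are at least $n$. The number of twist classes of absolutely cuspidal representations of rank $n$ which occur in the semi-derived Ringel-Hall algebra of $\operatorname{coh}(\X_{k_m})$ is a Lefschetz function of $m$.
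\end{corollary}
\begin{proof}
Complete flags occur at every point of $S$. So $\pi$ occurs if and only if it is unramified on $U$ and has Iwahori-fixed vectors at $S$. By the local Langlands correspondence, this means that $\cl_\pi$ has unipotent local monodromy. Hence the number is $N_m(\tau)$ for the trivial type $\tau$ of rank $n$.
\end{proof}

\begin{example}
Let $X=\mathbb P^1$, let $D=S$ consist of four rational points, and let $\tau$ be trivial of rank two. Condition \eqref{eq:D} served only to produce $\psi$-vectors. Here they exist already for reduced $D$, and $\ch_\tau$ is the part on which each of the four groups $\GL_2(k)$ acts through the Steinberg representation $\mathrm{St}$.

We have $\kappa=2$ and $b=3$. The $p$-bounded bundles are $\co(1)^{\oplus2}$, $\co(2)\oplus\co$ and $\co(3)\oplus\co(-1)$. The invariants of their automorphism groups in $\mathrm{St}^{\otimes4}$ have dimensions $q+1$, $2$ and $1$. So $G_1(\tau)=q+4$. Apart from $\ce(\tau)$, the set $\cm(\tau)$ consists of the four multisets $\{(\mathbf 1,\lambda),(\mathbf 1,-\lambda)\}$ with $0\leq\lambda\leq3$. Hence $N_1(\tau)=q$, in agreement with \cite{DF}.
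\end{example}

\end{document}
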